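\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathptmx}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Sel}{\operatorname{Sel}_2}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\Sha}{\mathrm{III}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\begin{document}

\begin{center}
\Large An Asymptotic Expansion for the Number of\\ Quadratic Twists with Small Selmer Rank
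\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\textbf{Abstract}\quad
For an elliptic curve $E/\Q$ without a rational point of order $2$, we count the square-free $D$ with $|D|<X$ for which the twist $E_D$ has $2$-Selmer rank at most $1$. We prove unconditionally that this count has an infinite asymptotic expansion $\sum c_kX/(\log X)^{\alpha_k}$ with explicit exponents. The leading term is due to Smith. The next exponent is $3/16$ if the discriminant of $E$ is a square, and $3/8$ otherwise. In the first case every coefficient is positive. In the second case each lower order coefficient is nonzero for infinitely many twists of $E$, and takes both signs when congruence conditions are imposed on $D$.
\end{quote}

\section{Introduction}\label{sec:intro}

Fix an elliptic curve $E:y^2=F(x)$, where $F$ is a monic integral cubic of discriminant $\Delta$. Write $E_D$ for the twist $Dy^2=F(x)$, and put
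$$\cN(E,X)=\#\{|D|<X : D\text{ square-free},\ \dim\Sel(E_D)\le 1\}.$$
For $k\ge0$ define
$$\alpha_k=\begin{cases}
\frac14\,(1-4^{-k}) & \text{if $\Delta$ is a square},\\[3pt]
\frac23-\frac12\,2^{-k}-\frac16\,4^{-k} & \text{otherwise}.
\end{cases}$$
The two sequences begin $0,\frac3{16},\frac{15}{64},\frac{63}{256}$ and $0,\frac38,\frac{17}{32},\frac{77}{128}$. Our main result is

\begin{theorem}\label{thm:main}
Suppose that $E(\Q)[2]=0$. There are real numbers $c_k=c_k(E)$ such that, for every $K\ge1$,
\begin{equation}\label{eq:main}
\cN(E,X)=\sum_{k=0}^{K-1}c_k\,\frac{X}{(\log X)^{\alpha_k}}+O_{E,K}\left(\frac{X}{(\log X)^{\alpha_K}}\right).
\end{equation}
Here $c_0=\frac{18}{\pi^2}\prod_{i\ge1}(1+2^{-i})^{-1}$. If $\Delta$ is a square, then $c_k(E)>0$ for all $k$. If it is not, then for each $k$ there are infinitely many square-free $d$ with $c_k(E_d)\ne0$.
\end{theorem}

Chang \cite{chang} proved that $\cN(E,X)\gg X/(\log X)^\alpha$ for some $\alpha<1$. Smith \cite[Theorem 1.5]{smith1} proved that $\cN(E,X)\sim c_0X$. His theorem treats all $2$-power Selmer groups at once, with relative error $\exp(-c\sqrt{\log\log\log X})$ \cite[Theorem 2.14]{smith2}. By Theorem \ref{thm:main}, the difference $\cN(E,X)-c_0X$ is asymptotic to a positive multiple of $X/(\log X)^{3/16}$ whenever $\Delta$ is a square. For the other curves it is $O(X/(\log X)^{3/8})$, and this order is attained in every twist class.

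A \emph{congruence family} is a nonempty set of square-free integers defined by conditions on their images in $\Q_v^*/\Q_v^{*2}$ at finitely many places $v$. When such conditions are allowed, every exponent $\alpha_k$ occurs for every curve.

\begin{theorem}\label{thm:family}
Suppose that $E(\Q)[2]=0$, let $r\ge0$, and let $\cF$ be a congruence family. The number of $D\in\cF$ with $|D|<X$ and $\dim\Sel(E_D)=r$ has an expansion of the form \eqref{eq:main}, with coefficients $c_k(r,\cF)$ and an implied constant that also depends on $r$ and $\cF$.

Let $k\ge1$ and put $c_k(\cF)=c_k(0,\cF)+c_k(1,\cF)$. If $\Delta$ is a square, then $c_k(\cF)>0$ for all $\cF$. If it is not, then $c_k(\cF)$ takes both positive and negative values as $\cF$ varies.
\end{theorem}

\begin{corollary}\label{cor:main}
Suppose that $E(\Q)[2]=0$. The number of square-free $|D|<X$ with $\operatorname{rank}E_D(\Q)=0$ and $\Sha(E_D)[2]=0$ has an expansion of the form \eqref{eq:main}, with leading coefficient $c_0/3$. If the groups $\Sha(E_D)$ are finite, the same holds for rank $1$, with leading coefficient $2c_0/3$. When $\Delta$ is a square, all coefficients in both expansions are positive.
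\end{corollary}

Our results fall short in one main respect. When $\Delta$ is not a square, we do not prove that $c_1(E)\neq0$ for each individual curve. The coefficient is then given by a limit with no evident sign, whereas for square $\Delta$ it is a finite sum of positive Euler products. Also, the expansion does not reach terms beyond the limiting exponent $1/4$ or $2/3$, and the implied constants are ineffective.

For curves with full rational $2$-torsion, the study of the distribution of $2$-Selmer ranks goes back to Heath-Brown \cite{hb}, Swinnerton-Dyer \cite{sd} and Kane \cite{kane}; see also \cite{watkins,pt}. Mazur and Rubin \cite{mr} proved lower bounds like Chang's for prescribed Selmer ranks over number fields. Klagsbrun, Mazur and Rubin \cite{kmr2} found the distribution for $S_3$-cubics under a different ordering of the twists. Explicit rates of convergence were obtained by Park \cite{park} over function fields and by Koymans and Pagano \cite{kp} for random R\'edei matrices. Shankar and Taniguchi \cite{st} found a secondary term, of a different kind, for the average of $\#\Sel$ over all elliptic curves.

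Several ideas below come from this literature. The Markov chain in Lemma \ref{lem:generic} is that of \cite{sd,kmr2}. The reduction of moments to maximal isotropic subspaces in Lemma \ref{lem:cyclic} follows Heath-Brown's method of unlinked variables. The division of the prime factors of $D$ into three ranges, handled by the Chebotarev theorem and by a bilinear estimate, follows Smith. What we add is a spectral expansion that is uniform in the contribution of the small primes, and the convergence of the resulting coefficients. For square $\Delta$ we also evaluate exactly the effect of the $\F_4$-structure on $E[2]$.

Section \ref{sec:selmer} expresses the Selmer group as the kernel of a symmetric form and outlines the argument. Section \ref{sec:lemmas} contains the lemmas on random forms and on character sums. The theorems and the corollary are proved in Section \ref{sec:proof}.

\section{Computing the $2$-Selmer group}\label{sec:selmer}

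From now on $E(\Q)[2]=0$. Put $V=E[2]$, $M=\Q(V)$, $G=\Gal(M/\Q)$ and $\F=\operatorname{End}_G(V)$. If $\Delta$ is a square (the \emph{cyclic case}), then $G\cong C_3$ and $\F=\F_4=\F_2(\zeta)$. Otherwise (the \emph{generic case}), $G\cong S_3$ and $\F=\F_2$. In both cases $V$ is irreducible and $H^1(G,V)=0$. We write $\bar a=a^2$ for $a\in\F$, and $\Tr$ for the trace from $\F$ to $\F_2$. Dimensions and bilinear forms are over $\F_2$ unless we say otherwise.

Let $S$ be a finite set of places containing $\infty$ and the primes dividing $2\Delta$, such that the primes above $S$ generate the class group of $M$. Put $H_v=H^1(\Q_v,V)$, with Tate pairing $\langle\,,\rangle_v$. For a finite set $T\supset S$, put $H_T=\bigoplus_{v\in T}H_v$, and let $W_T\subset H^1(\Q,V)$ consist of the classes unramified outside $T$. A class in the kernel of $W_T\to H_T$ restricts to an unramified homomorphism on $G_M$ that is split above $S$, so it is zero. We therefore regard $W_T$ as a subspace of $H_T$.

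Let $\Lambda_v(D)\subset H_v$ be the image of the local Kummer map of $E_D$. It depends only on the class of $D$ in $\Q_v^*/\Q_v^{*2}$. We use two standard facts.
\begin{enumerate}
\item[(a)] There are quadratic forms $q_v:H_v\to\F_2$, independent of $D$, with polar forms $\langle\,,\rangle_v$, for which every $\Lambda_v(D)$ is Lagrangian. This means that it is its own orthogonal complement and that $q_v$ vanishes on it. The space $W_T$ is Lagrangian for $q=\sum_{v\in T}q_v$. See \cite[\S4]{pr} and \cite[Lemma 5.2 and the proof of Theorem 3.9]{kmr1}.
\item[(b)] Let $p\notin S$ and let $D$ be square-free. If $p\nmid D$, then $\Lambda_p(D)$ is the unramified subspace $H_p^\ur$. If $p\mid D$, it is a complement to $H_p^\ur$. If $p$ splits completely in $M$, the two square classes of odd valuation give different complements. See \cite[Lemmas 2.10 and 2.11]{mr} and \cite[\S5]{kmr1}.
\end{enumerate}
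Since $\F^*$ preserves the Weil pairing, $\langle ax,y\rangle=\langle x,\bar ay\rangle$ for $a\in\F$. Hence $\langle\,,\rangle=\Tr h$ for a nondegenerate form $h$, which is alternating in the generic case and Hermitian in the cyclic case. In the cyclic case $H_\infty$ is a line over $\F_4$, so the nonzero vector $x_\infty\in\Lambda_\infty(D)$ satisfies
\begin{equation}\label{eq:real}
q(x_\infty)=0,\qquad h(x_\infty,x_\infty)=1.
\end{equation}

An \emph{$S$-class} is the set of square-free integers with a given image in $\prod_{v\in S}\Q_v^*/\Q_v^{*2}$. Fix an $S$-class $\cC$. Its members have the form $d_0N$, where $d_0$ is a fixed integer supported on $S$, and $N$ is positive, square-free and prime to $S$. Let $\Q(S,2)$ be the group of order $2^{|S|}$ generated modulo squares by $-1$ and the primes in $S$. By quadratic reciprocity, $d_0N\in\cC$ if and only if the Jacobi symbols $\leg uN$, for $u\in\Q(S,2)$, take prescribed values. Put $\Lambda_S=\bigoplus_{v\in S}\Lambda_v(D)$ for any $D\in\cC$.

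\begin{lemma}\label{lem:complement}
There is an $h$-isotropic $\F$-subspace $W^*\subset H_S$ that is complementary to both $W_S$ and $\Lambda_S$.
\end{lemma}

\begin{proof}
By Witt's theorem, $W_S$ has $h$-isotropic complements over $\F$. Choose one, $W^*$, for which $J=W^*\cap\Lambda_S$ is as small as possible, and suppose that $J\ne0$. For $w\in W_S$, the map $\gamma(x)=x+h(x,w)w$ is an isometry fixing $W_S$, so $\gamma W^*$ is another such complement. If $x\in W^*$ and $\gamma x\in\Lambda_S$, then
\begin{equation}\label{eq:transvection}
0=\langle\gamma x,j\rangle=\Tr\big(h(x,w)h(w,j)\big)\qquad(j\in J).
\end{equation}
If $h(w,J)=\F$, this forces $h(x,w)=0$. Then $\gamma W^*\cap\Lambda_S$ is a proper subspace of $J$, a contradiction. Such a $w$ exists unless $\F=\F_4$ and $J=\{0,j\}$.

In that case $\zeta j\notin\Lambda_S$, so $h(\cdot,j)$ is nonzero on $\Lambda_S$. On $\Lambda_S$ the form $h$ takes values in $\F_2$, and $x\mapsto h(x,x)$ is additive and nonzero by \eqref{eq:real}. So some $l\in\Lambda_S$ has $h(l,j)=h(l,l)=1$. Let $w$ be the component of $l$ in $W_S$, so that $h(w,j)=1$. Suppose that $x\in W^*$ and $\gamma x\in\Lambda_S$. By \eqref{eq:transvection}, $h(x,w)\in\F_2$. If $h(x,w)=0$, then $x\in J$ and hence $x=0$. If $h(x,w)=1$, then $\gamma x\in l+J$, so $h(\gamma x,\gamma x)=1$, which is impossible. Thus $\gamma W^*\cap\Lambda_S=0$, again a contradiction.
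\end{proof}

Fix such a $W^*$, and put
$$Y_S=H_S/W^*,\qquad Y_p=H_p/H_p^\ur,\qquad Y_N=\bigoplus_{p\mid N}Y_p,\qquad \|N\|=\dim Y_N.$$
Thus $\|p\|$ is $2$, $1$ or $0$ according as Frobenius at $p$ has order $1$, $2$ or $3$ in $G$. In particular $(-1)^{\|N\|}=\leg\Delta N$.

Let $N$ be any positive square-free integer prime to $S$, and let $T=S\cup\{p\mid N\}$. Both $W_T$ and $\Lambda_S\oplus\bigoplus_{p\mid N}\Lambda_p(d_0N)$ are complementary to the isotropic subspace $W^*\oplus\bigoplus_{p\mid N}H_p^\ur$. So each $x\in Y_S\oplus Y_N$ has a unique lift $\beta(x)$ in the first space and a unique lift $\lambda(x)$ in the second. The global class $\beta(x)$ is $\F$-linear in $x$, and it does not change when $N$ is replaced by a multiple. Define
$$b_N(x,y)=\langle\beta(x),\lambda(y)\rangle\qquad(x,y\in Y_S\oplus Y_N).$$

\begin{lemma}\label{lem:form}
The form $b_N$ is symmetric, and has the following properties.
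\begin{enumerate}
\item[(i)] If $d_0N\in\cC$, then $\ker b_N\cong\Sel(E_{d_0N})$.
\item[(ii)] There is $e_0\in Y_S$, independent of $N$, such that $b_N(x,x)=b_N(e_0,x)$ for all $x$. In the cyclic case $e_0\ne0$.
\item[(iii)] The restriction of $b_N$ to $Y_S$ is $b_1$. If $y\in Y_p$ and $x$ has no component in $Y_p$, then $b_N(x,y)=\langle\beta(x),y\rangle_p$.
\item[(iv)] If $\|p\|=2$ and $y_1,y_2$ is a basis of $Y_p$, then $(-1)^{b_N(y_1,y_2)}\leg{N/p}{p}$ is the same for all $N$ divisible by $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Expanding $\langle\beta(x)+\lambda(x),\beta(y)+\lambda(y)\rangle=0$ gives the symmetry. The local conditions are Lagrangian, so $x\in\ker b_N$ exactly when $\beta(x)$ satisfies them. This proves (i), and (iii) follows from the definition.

The form $q$ is additive on $W^*$, so there it equals $\langle\beta(e_0),\cdot\rangle$ for a unique $e_0\in Y_S$. Both functions vanish on each $H_p^\ur$. Therefore
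$$b_N(x,x)=q\big(\beta(x)+\lambda(x)\big)=\langle\beta(e_0),\beta(x)+\lambda(x)\rangle=b_N(e_0,x).$$
Suppose that $e_0=0$ in the cyclic case. Then $q(x)$ and $h(x,x)$ vanish on $W_S$ and on $W^*$ and have the same polar form. So they agree on $H_S$, contrary to \eqref{eq:real}.

The restriction of $b_N$ to $Y_p$ depends only on $\Lambda_p(d_0N)$. It also determines this subspace, because $H_p^\ur$ and $Y_p$ are dual. By (b), it changes when $\leg{N/p}p$ does. Its diagonal entries are independent of $N$ by (ii) and (iii), and (iv) follows.
\end{proof}

The sign in (iv) is essentially the spin of \cite{fimr}. We shall need no information about its distribution.

\begin{lemma}\label{lem:border}
Let $b$ be a symmetric form on $Y\oplus\F_2y$ with $b(x,x)=b(e_0,x)$ for all $x$, where $e_0\in Y$. Then $\dim\ker b-\dim\ker(b|_Y)$ equals $1$ if $b(\cdot,y)$ vanishes on $\ker(b|_Y)$, and $-1$ otherwise.
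\end{lemma}

\begin{proof}
In the first case some $y'\in y+Y$ is orthogonal to $Y$. Then $b(y',y')=b(e_0,y')=0$, so $\ker b=\ker(b|_Y)\oplus\F_2y'$. In the second case $\ker b=\{x\in\ker(b|_Y):b(x,y)=0\}$.
\end{proof}

It follows that $\dim\ker b_N\equiv\dim\ker b_1+\|N\|\pmod2$. So the Selmer rank has constant parity on $\cC$, which we call the \emph{parity of $\cC$}.

Let $z$ exceed the primes in $S$. Throughout, $m$ denotes a square-free product of primes $p\le z$ outside $S$, and $n$ a square-free product of primes $p>z$. By Lemma \ref{lem:form}, the restriction of $b_{mn}$ to $Y_0=Y_S\oplus Y_m$ depends only on $m$ and on $\epsilon=\big(\leg np\big)_{p\mid m}$. We denote it by $b_{m,\epsilon}$, or by $b_0$ when $m$ and $\epsilon$ are fixed.

Call a symmetric extension $b$ of $b_0$ to $Y=Y_0\oplus\bigoplus_{p\mid n}Y_p$ \emph{admissible} if
\begin{itemize}
\item $b(x,x)=b(e_0,x)$ for all $x\in Y$;
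\item $b(ax,y)=b(x,\bar ay)$ for $a\in\F$, whenever $x$ and $y$ lie in different summands.
\end{itemize}
The form $b_{mn}$ is admissible. Let $P_r(b_0,n)$ be the proportion of admissible extensions whose kernel has dimension $r$.

The proof runs as follows. We show that $b_{mn}$ behaves like a random admissible extension of $b_{m,\epsilon}$, without saying anything about $b_{m,\epsilon}$ itself. We expand $P_r(b_0,n)$ in a series of multiplicative functions of $n$, whose mean values on the primes are the numbers $1-\alpha_k$. Summing over $n$ gives \eqref{eq:main}, with coefficients that depend on $z$. The count itself does not depend on $z$, and $\log z$ may be any small power of $\log X$. This forces the coefficients to converge rapidly as $z\to\infty$.

\section{Lemmas}\label{sec:lemmas}

Implied constants may depend on $E$, $S$, $\cC$, $r$ and $K$. We begin with the passage from moments to probabilities. For $0\le l\le k$ let
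$$I(k,l)=\prod_{i=l+1}^k(4^i-1)\Big/\prod_{i=1}^{k-l}(2^i-1).$$
This is the number of isotropic subspaces of dimension $k-l$ in the symplectic space $\F_2^{2k}$. Put $I(k,l)=0$ for $l>k$, and define
$$\Phi_r(x)=\prod_{\substack{i\ge0,\ i\ne r\\ i\equiv r\ (2)}}\frac{1-2^{-i}x}{1-2^{r-i}}=\sum_{k\ge0}g_kx^k,\qquad \nu_l(r)=\sum_{k\ge l}g_kI(k,l).$$
For integers $\rho\ge0$ with $\rho\equiv r\pmod 2$, the value $\Phi_r(2^\rho)$ is $1$ if $\rho=r$ and $0$ otherwise. Euler's identity
\begin{equation}\label{eq:euler}
\prod_{i\ge1}(1+xu^{-i})=\sum_{k\ge0}\frac{x^k}{(u-1)(u^2-1)\cdots(u^k-1)}\qquad(u>1)
\end{equation}
shows that $g_k\ll2^{k-k^2}$. We also have
\begin{equation}\label{eq:Ibound}
2^{k-k^2}I(k,l)\le 2^{l-l^2}\,2^{-(k-l)(k-l-5)/2},
\end{equation}
so the series for $\nu_l(r)$ converges absolutely.

\begin{lemma}\label{lem:invert}
Put $\nu=\prod_{i\ge1}(1+2^{-i})^{-1}$. Then
$$\nu_l(0)=\frac{(-1)^l\,\nu}{\prod_{i=1}^l(4^i-1)},\qquad \nu_l(1)=2^{1-l}\nu_l(0).$$
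If $x=2^\rho$ with $\rho\ge0$ and $\rho\equiv r\pmod2$, then for every integer $k_0\ge1$,
\begin{equation}\label{eq:truncate}
\Phi_r(x)=\sum_{k<k_0}g_kx^k+O\big(k_0\,2^{k_0-k_0^2}x^{k_0}\big).
\end{equation}
\end{lemma}

\begin{proof}
For $r\le1$, compute $g_k$ from \eqref{eq:euler} with $u=4$, and then sum over $k$ using \eqref{eq:euler} with $u=2$. This gives
$$\nu_l(r)=\frac{(-2^{-r})^l}{\prod_{i=1}^l(4^i-1)}\prod_{i\ge1}\frac{1-2^{-r-i}}{1-4^{-i}},$$
which is the first claim. The numbers $t_k=2^{k-k^2}x^k$ satisfy $t_{k+1}/t_k=4^{-k}x$. If $x\le4^{k_0-1}$, then $\sum_{k\ge k_0}t_k\ll t_{k_0}$. Otherwise $|\Phi_r(x)|\le1=t_0\le\dots\le t_{k_0}$. In both cases \eqref{eq:truncate} follows.
\end{proof}

\begin{lemma}\label{lem:generic}
Assume the generic case. There are monic polynomials $\phi_l$ of degree $l$, with $\phi_1(x)=x-3$, for which the following holds. If $x_0=|\ker b_0|$, $s=\|n\|$ and $r\equiv\dim\ker b_0+s\pmod2$, then
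$$P_r(b_0,n)=\sum_{l<K}\nu_l(r)\,\phi_l(x_0)\,2^{-ls}+O\big(x_0^K\,2^{-Ks}\big).$$
For $l\ge1$, the polynomial $\phi_l$ takes both signs on $\{1,2,4,8,\dots\}$.
\end{lemma}

\begin{proof}
Adjoin basis vectors of $Y_n$ one at a time. Each new row is uniformly random off the diagonal. By Lemma \ref{lem:border}, the size $x$ of the kernel is a Markov chain, which moves to $2x$ with probability $1/x$ and to $x/2$ otherwise. Its transition operator acts on polynomials by
\begin{equation}\label{eq:operator}
x^k\longmapsto 2^{-k}x^k+(2^k-2^{-k})x^{k-1}.
\end{equation}
Let $\phi_l$ be the monic eigenpolynomial with eigenvalue $2^{-l}$. By \eqref{eq:operator}, its coefficient of $x^i$ is at most $4^{i+1}$ times its coefficient of $x^{i+1}$ in absolute value, for $i<l$. Hence $|\phi_l(x)|\le2^{l^2+2l}x^l$ for $x\ge1$.

Write $x^k=\sum_lJ(k,l)\phi_l(x)$. Then $J(l,l)=1$, and \eqref{eq:operator} gives $(2^{k-l}-1)J(k,l)=(4^k-1)J(k-1,l)$ for $k>l$. So $J=I$. Taking the expected value of $\Phi_r$ after $s$ steps, we get
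$$P_r(b_0,n)=\sum_kg_k\sum_{l\le k}I(k,l)\,\phi_l(x_0)\,2^{-ls}.$$
By \eqref{eq:Ibound}, the terms with a given $l$ have total absolute value $O((8x_02^{-s})^l)$. This proves the estimate if $16x_0\le2^s$. Otherwise $P_r$ and each main term are already $O(x_0^K2^{-Ks})$.

Finally, the positive weights $\pi_\rho=\prod_{i=1}^\rho 2/(2^i-1)$ satisfy $\pi_\rho2^{-\rho}=\pi_{\rho+1}(1-2^{-\rho-1})$, so they are stationary for the chain. Hence $\sum_\rho\pi_\rho\phi_l(2^\rho)=0$ for $l\ge1$, and the last claim follows.
\end{proof}

In the cyclic case, every symmetric form $b$ on an $\F$-vector space is uniquely $\Tr\eta+\Tr\theta$, with $\eta$ Hermitian (linear in the first variable) and $\theta$ symmetric and $\F$-bilinear. We have
\begin{equation}\label{eq:theta}
b(x,x)=\Tr\theta(x,x),\qquad b(\zeta x,y)+b(x,\bar\zeta y)=\Tr\theta(x,y).
\end{equation}
Let $t(b)$ be the rank of $\theta$ over $\F$, and put $\mu_j=\frac14+\frac34\,4^{-j}$.

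\begin{lemma}\label{lem:cyclic}
Assume the cyclic case. There are absolute constants $R_j>0$, with $R_0=1$, for which the following holds. If $s=\|n\|/2$ and $r\equiv\dim\ker b_0\pmod2$, then
$$P_r(b_0,n)=\sum_{j<K}R_j\,\nu_{2j}(r)\,4^{-jt(b_0)}\mu_j^s+O\big(|Y_0|\,\mu_K^s\big).$$
\end{lemma}

\begin{proof}
Extend $e_0$ to an $\F$-basis $e_0,\dots,e_d$ of $Y_0$. Let $e_{d+1},\dots,e_{d+s}$ generate the nonzero spaces $Y_p$ with $p\mid n$, and call the indices $i>d$ \emph{new}. In this basis, admissibility says that for each new $i$,
\begin{equation}\label{eq:admissible}
\theta_{ii}=\eta_{0i},\qquad\theta_{i'i}=0\quad(i'\ne i).
\end{equation}
For a random admissible $b$, the entries $\eta_{i'i}$ with $i$ new and $i'\le i$ are independent. They are uniform in $\F_4$ for $i'<i$, and in $\F_2$ for $i'=i$. In particular, $t(b)-t(b_0)$ is binomial with parameters $s$ and $3/4$.

\smallskip
\emph{Step 1: reduction of the moments.} By orthogonality of characters,
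\begin{equation}\label{eq:moment}
|\ker b|^k=|Y|^{-k}\sum_{x,y\in Y^k}(-1)^{\sum_lb(x_l,y_l)}.
\end{equation}
Write $(x,y)=\sum_ie_i\otimes u_i$ in $Y^{2k}=Y\otimes_\F\F^{2k}$. On $\F^{2k}=\F^k\times\F^k$, let $Q(v,v')=v\cdot v'$, and let $[\,,]$ be its polar form. Then
\begin{equation}\label{eq:phase}
\begin{split}
\sum_lb(x_l,y_l)={}&\sum_i\Big(\eta_{ii}[u_i,\bar u_i]+\Tr\big(\theta_{ii}Q(u_i)\big)\Big)\\
&+\sum_{i<i'}\Tr\big(\eta_{ii'}[u_i,\bar u_{i'}]+\theta_{ii'}[u_i,u_{i'}]\big).
\end{split}
\end{equation}
Let $U$ run over the maximal isotropic subspaces for the Hermitian form $[u,\bar u']$. They have $\F$-dimension $k$, and there are $\prod_{i=1}^k(2^{2i-1}+1)\ll2^{k^2}$ of them. Let $G(b,U)$ be the part of \eqref{eq:moment} in which $u_i\in U$ for all $i\ge1$. Trivially $|G(b,U)|\le4^k$.

Average \eqref{eq:moment} over the entries $\eta_{i'i}$ with $i$ new and $1\le i'\le i$. A term survives only if the new vectors $u_i$ span an isotropic subspace $U'$ for the Hermitian form, and $u_1,\dots,u_d$ are orthogonal to $U'$. There are $O(2^{k^2}4^{ak})$ such subspaces of $\F$-dimension $k-a$. Together they contribute $O(2^{k^2}4^k4^{a(k+d-s)})$. The terms with $a=0$ are exactly the terms of $\sum_UG(b,U)$ in which the new vectors span $U$. In the other terms of that sum the new vectors lie in a hyperplane of $U$, so these contribute $O(2^{k^2}4^{2k-s})$. Hence, for $k+d<s$,
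\begin{equation}\label{eq:step1}
\Ex\,|\ker b|^k=\sum_U\Ex\,G(b,U)+O\big(2^{k^2}4^{2k+d-s}\big).
\end{equation}

The radical of $[\,,]$ on $U$ is $U\cap\bar U=\F U_0$, where $U_0=U\cap\F_2^{2k}$. Write $\dim U_0=k-2j$, and call $j$ the \emph{index} of $U$. Choosing $U_0$ first, we see that there are $I(k,2j)n_j$ subspaces of index $j$, where $n_j$ is their number when $k=2j$. The subspace
$$U_1=\{(v_1,v_2,\bar\zeta v_2,\zeta v_1):v_1,v_2\in\F\}\subset\F^4$$
has index $1$. Orthogonal sums of copies of $U_1$ show that $n_j>0$.

\smallskip
\emph{Step 2: evaluation of $G(b,U)$.} Suppose that $t(b)>t(b_0)$. We claim that
\begin{equation}\label{eq:gauss}
G(b,U)=4^{-j\tau}\quad\text{for all $k$ and all $U$ of index $j$},
\end{equation}
where $\tau\in\{t(b)-1,\,t(b)-2\}$ and the parity of $\tau$ depends only on $b_0$.

By \eqref{eq:admissible}, $b$ pairs $\F e_0$ perfectly with some new $\F e_i$. So the orthogonal complement $Y^\circ$ of $\F e_0$ under $b$ has codimension $2$ in $Y$. Put $Z=\F e_0\cap Y^\circ$, which depends only on $b_0$. Let $Y'\cong Y^\circ/Z$ be the image of $Y^\circ$ in $Y/\F e_0$. Since $b(x,x)=b(e_0,x)$, the form $b$ induces an alternating form $b'$ on $Y'$.

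Consider the sum of $(-1)^{b(x,y)}$ over a pair of cosets $\tilde x,\tilde y$ of $\F e_0$. It vanishes unless both cosets lie in $Y'$, and then it equals $4|Z|(-1)^{b'(\tilde x,\tilde y)}$. As $|Y|=4|Z||Y'|$, we obtain
$$G(b,U)=|Y'|^{-k}\sum(-1)^{\sum_lb'(x_l,y_l)},$$
where the sum is over the $(x,y)\in(Y')^{2k}$ that lie in $(Y/\F e_0)\otimes_\F U$.

Extend $b'$ to an alternating form $\Tr\eta'+\Tr\theta'$ on $Y/\F e_0$. By \eqref{eq:theta}, $\theta'$ is alternating. Let $Y''=Y'\cap\zeta Y'$, the largest $\F$-subspace of $Y'$. Take an $\F$-basis of $Y''$ consisting of $a$ mutually orthogonal hyperbolic pairs for $\theta'$ and a basis of the radical of $\theta'|_{Y''}$. Adjoin $a'$ vectors that form an $\F_2$-basis of $Y'$ modulo $Y''$. All these vectors are independent over $\F$.

In the resulting coordinates, $u_i$ runs over $U$ for the basis vectors in $Y''$, and over $U_0$ for the other $a'$ vectors. In the analogue of \eqref{eq:phase}, the terms involving $\eta'$ vanish, and so do the terms involving a vector of $U_0$. There remains one term $\Tr[u_i,u_{i'}]$ for each hyperbolic pair. The mean of $(-1)^{\Tr[u,u']}$ on $U\times U$ is $4^{-2j}$, and $|U_0|=2^k4^{-j}$. This gives \eqref{eq:gauss} with $\tau=2a+a'$. Moreover $\tau\equiv\dim Y'\equiv\dim Z\pmod2$.

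To determine $\tau$, compute $G(b,U_1)$ directly. Here $x_1,x_2\in Y$ are arbitrary, while $y_1\in\bar\zeta x_2+\F e_0$ and $y_2\in\zeta x_1+\F e_0$. Summing over $y_1,y_2$ and using \eqref{eq:theta}, we find
$$4^{-\tau}=|Y^\circ|^{-2}\sum_{x_1,x_2\in Y^\circ}(-1)^{\Tr\theta(x_1,x_2)}.$$
So $2\tau$ is the rank of $\Tr\theta$ on $Y^\circ$. For $x\in\ker\theta$ and $c\in\F$ we have $b(x,\bar ce_0)=b(cx,e_0)=b(cx,cx)=0$. Thus $\ker\theta\subset Y^\circ$, and $Y^\circ/\ker\theta$ has codimension $2$ in a nondegenerate space of dimension $2t(b)$. It follows that $2t(b)-4\le2\tau\le2t(b)-2$, as claimed.

\smallskip
\emph{Step 3: conclusion.} For $t(b)>t(b_0)$ we can rewrite \eqref{eq:gauss} as
$$G(b,U)=\frac{16^j+4^j}2\,4^{-jt(b)}\pm\frac{16^j-4^j}2\,(-4^{-j})^{t(b)},$$
with a sign that depends only on $b_0$. The event $t(b)=t(b_0)$ has probability $4^{-s}$. Also $16^j\le4^k$, and $0<\frac14-\frac34\,4^{-j}<\frac14$ for $j\ge1$. Averaging over the binomial distribution gives
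$$\Ex\,G(b,U)=\tfrac12(16^j+4^j)\,4^{-jt(b_0)}\mu_j^s+O(4^{k-s}).$$
Put $R_j=\frac12(16^j+4^j)n_j$. For $k+d<s$, equation \eqref{eq:step1} becomes
\begin{equation}\label{eq:moments}
\Ex\,|\ker b|^k=\sum_{j\le K}R_j\,I(k,2j)\,4^{-jt(b_0)}\mu_j^s+O\big(2^{k^2}16^k4^d\mu_{K+1}^s\big).
\end{equation}

Let $k_0=\lfloor3\sqrt s\rfloor+1$. If $k_0+d\ge s$, then $4^d\mu_K^s\ge4^{-k_0}(4\mu_K)^s\gg1$, and the lemma is trivial. Otherwise, take expected values in \eqref{eq:truncate} with $x=|\ker b|$, which has the required parity by Lemma \ref{lem:border}, and insert \eqref{eq:moments}. The errors from \eqref{eq:moments} add up to $O(k_032^{k_0}4^d\mu_{K+1}^s)$, which is $O(4^d\mu_K^s)$. By \eqref{eq:Ibound}, completing the sums over $k$ to $\nu_{2j}(r)$ costs $O(2^{-k_0^2/3})=O(4^{-s})$. The same bound covers the contribution of the main terms of \eqref{eq:moments} to the error in \eqref{eq:truncate}. Finally, the term $j=K$ is $O(\mu_K^s)$.
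\end{proof}

Next we express the entries of $b_N$ as character values. Fix a representative $g$ of each conjugacy class of $G$. A \emph{marked prime of type $g$} is a prime $\fp$ of the fixed field $M^g$, of degree one over some $p\notin S$, whose Artin symbol in $M/M^g$ is $g$. Every $p$ with Frobenius in the class of $g$ lies below the same number of these, and this number is between $1$ and $6$.

A marking identifies $V(\Q_p)$ with $V^g$. Cup product with the character of $\Q_p(\sqrt p)$ then gives an $\F$-linear identification $V^g=Y_p$. For $\xi\in H^1(\Q,V)$ and $y\in V^g$, the Weil pairing of $\xi$ with $y$ is a character $\chi_{\xi,y}:G_{M^g}\to\{\pm1\}$. If $\xi$ is unramified at $p$, the Tate pairing of $\xi$ and $y$ is the Hilbert symbol of this unramified character with $p$. Thus
\begin{equation}\label{eq:symbol}
(-1)^{\langle\xi,y\rangle_p}=\chi_{\xi,y}(\fp).
\end{equation}
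We write $\chi_u$ for the character of $\Q(\sqrt u)$, so that $\chi_u(\fp)=\leg up$.

\begin{lemma}\label{lem:independent}
Let $I\subset G_M$ be a closed normal subgroup of $G_\Q$. Suppose that $\xi_1,\dots,\xi_d\in H^1(\Q,V)$ have $\F$-linearly independent restrictions to $I$. If $\chi_u\prod_i\chi_{\xi_i,y_i}$ is trivial on $I$, then every $y_i$ is zero and $\chi_u$ is trivial on $I$.
\end{lemma}

\begin{proof}
The map $(\xi_i):I\to V^d$ is $G_\Q$-equivariant. It is onto, because a proper submodule of $V^d$ satisfies a nontrivial $\F$-linear relation. The $y_i$ define a character of $V^d$ whose pullback to $I$ is $\chi_u$. This character is therefore $G$-invariant, and so it is trivial.
\end{proof}

\begin{lemma}\label{lem:analytic}
Let $L$ be a subfield of $M$, and let $\fq$ run over its prime ideals.
\begin{enumerate}
\item[(i)] Let $B\ge1$ and $z\ge3$. With at most one exception, the nontrivial finite order characters $\psi$ of $G_L$ with conductor of norm at most $\exp((\log z)^{1/3})$ satisfy
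$$\sum_{\Nm\fq\le x}\psi(\fq)\ll_B x\exp\big(-(\log z)^{1/3}\big)\qquad(x\ge z).$$
The exception, if any, is quadratic, and its conductor has norm greater than $(\log z)^{6B}$.
\item[(ii)] Let $2\le P\le x$. Let $(\psi_i)$ be a list of $O(P)$ quadratic characters of $G_L$ with conductors of norm $O(P^6)$, in which no character occurs more than six times. For any $|a_\fq|\le1$ and any intervals $J_i\subset[1,x]$,
$$\sum_i\Big|\sum_{\Nm\fq\in J_i}a_\fq\psi_i(\fq)\Big|\ll P^{1-1/98}\,x\log x.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By the prime ideal theorem \cite[Theorems 5.13 and 5.35]{ik}, the sum is $O(x^{\beta}+xe^{-c\sqrt{\log x}})$. The first term occurs only if $\psi$ is quadratic and $L(s,\psi)$ has an exceptional real zero $\beta$. The zeta function of a field of discriminant $d$ has at most one zero, counted with multiplicity, in $[1-1/(4\log|d|),1)$ \cite[Lemma 3]{stark}. Applying this to biquadratic extensions of $L$ shows that $1-\beta\gg(\log z)^{-1/3}$ for all but at most one $\psi$. Siegel's theorem for Hecke characters \cite{fogels} states that $1-\beta\gg_\varepsilon(\Nm\mathfrak f)^{-\varepsilon}$, where $\mathfrak f$ is the conductor. It gives the same bound whenever $\Nm\mathfrak f\le(\log z)^{6B}$.

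(ii) Detecting the intervals by additive characters costs a factor $\log x$, so we may assume that every $J_i$ is $[1,x]$. Call the sum $\Sigma$. Landau \cite{landau} proved, in a stronger form, that $\sum_{\Nm\fa\le y}\psi(\fa)\ll\Nm\mathfrak m\cdot y^{5/7}$ for nonprincipal $\psi$ modulo $\mathfrak m$ in a fixed field of degree at most $6$. H\"older's inequality with exponent $49$, followed by Cauchy's inequality, gives
$$\Sigma^{98}\ll P^{96}x^{49}\sum_{i,i'}\Big|\sum_{\Nm\fa\le x^{49}}\psi_i(\fa)\psi_{i'}(\fa)\Big|\ll P^{96}x^{49}\big(Px^{49}+P^{14}x^{35}\big)\ll P^{97}x^{98},$$
as required.
\end{proof}

Let $f$ be a multiplicative function supported on the square-free integers prime to $S$. Suppose that for $p\notin S$ the value $f(p)\in[-1,1]$ depends only on the Frobenius class of $p$ in $G$. Write its mean over $G$ as $1-\alpha$, and suppose that $0\le\alpha\le1$. Put
$$\kappa(f,z)=\frac1{\Gamma(1-\alpha)}\prod_{p\le z}\Big(1-\frac1p\Big)^{1-\alpha}\prod_{p>z}\Big(1+\frac{f(p)}p\Big)\Big(1-\frac1p\Big)^{1-\alpha}.$$
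The last product converges by the Chebotarev theorem, and tends to $1$ as $z\to\infty$. If $\alpha<1$, then $\kappa(f,z)$ is positive and of order $(\log z)^{\alpha-1}$. As usual, $\omega(m)$ is the number of prime factors of $m$.

\begin{lemma}\label{lem:lsd}
If $C\ge1$, $|a(m)|\le C^{\omega(m)}$ and $z\le X$, then
$$\sum_{mn\le X}a(m)f(n)=\kappa(f,z)\,\frac X{(\log X)^\alpha}\sum_m\frac{a(m)}m+O_{f,C}\left(\frac{X(\log z)^{C+2}}{\log X}\right).$$
\end{lemma}

\begin{proof}
The Selberg--Delange theorem \cite[Theorem 1]{gk}, together with the Chebotarev theorem for $M$, gives $\sum_{N\le x}f(N)=\kappa(f,1)x(\log x)^{-\alpha}+O(x/\log x)$. Hence, for all $d\ge1$,
\begin{equation}\label{eq:lsd}
\sum_{N\le X/d}f(N)=\frac Xd\left(\frac{\kappa(f,1)}{(\log X)^\alpha}+O\Big(\frac{1+\log d}{\log X}\Big)\right);
\end{equation}
this is trivial for $d>\sqrt X$. Let $f'$ be completely multiplicative, with $f'(p)=-f(p)$ for $p\le z$ and $f'(p)=0$ for $p>z$. Then $f*f'$ is the restriction of $f$ to the integers with no prime factor up to $z$. Multiply \eqref{eq:lsd} by $(a*f')(d)$ and sum over $d$. The lemma follows, because $\sum_d|(a*f')(d)|(1+\log d)/d\ll(\log z)^{C+2}$.
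\end{proof}

For a function $w$ with $|w(m)|\le1$, let $\Sigma(X,w)$ be the sum of $w(m)$ over all $mn\le X$ with $d_0mn\in\cC$ and $\dim\Sel(E_{d_0mn})=r$. In the generic case, let $\sigma$ be the value of $\leg\Delta N$ for $d_0N\in\cC$. In the cyclic case, put $\sigma=0$. Let $\Ex_\epsilon$ denote the average over $\epsilon\in\{\pm1\}^{\omega(m)}$.

\begin{proposition}\label{prop:equi}
Let $B\ge1$, and suppose that $\log z\le\log X\le(\log z)^B$. Then, uniformly in $w$,
$$\Sigma(X,w)=2^{-|S|}\sum_{mn\le X}w(m)\Big(1+\sigma\leg\Delta{mn}\Big)\,\Ex_\epsilon P_r(b_{m,\epsilon},n)+O_B\left(\frac{X(\log z)^3}{(\log X)^{2/3}}\right).$$
\end{proposition}

\begin{proof}
We may assume that $z$ is large. Suppose that a subfield $L\subset M$ has an exceptional character in Lemma \ref{lem:analytic}(i). Let $d_L$ be the product of the primes outside $S$ that divide the norm of its conductor. That norm is $O(d_L^6)$, so $d_L\gg\log X$.

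Each integer $mn$ contributes $O(1)$ to either side. We discard it in each of the following cases:
\begin{itemize}
\item some $d_L$ divides $m$;
\item $\omega(mn)>3\log\log X$;
\item every prime factor of $n$ splits completely in $M$ (this includes $n=1$).
\end{itemize}
The first two cases account for $O(X/\log X)$ integers, the second because $\sum_{N\le X}2^{\omega(N)}\ll X\log X$. The third is acceptable by Lemma \ref{lem:lsd}, as the split primes have density at most $1/3$.

Write $m=p_1\cdots p_{s_0}$ and $n=p_{s_0+1}\cdots p_s$ with $p_1<\dots<p_s$. Fix $s_0$, $s$ and the types $g_1,\dots,g_s$; there are $(\log X)^{O(1)}$ choices. We may sum over marked primes $\fp_i$ in place of the $p_i$, since this multiplies both sides by the same positive integer. Fix bases of $Y_S$ and of the spaces $V^g$, over $\F$ and over $\F_2$. With $b=b_{mn}$ and $p^*=\leg{-1}pp$, consider the following $O(s^2)$ signs.
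\begin{enumerate}
\item[(A)] The signs $(-1)^{b(x,y)}$, for $j>s_0$, for $y$ in the $\F_2$-basis of $Y_{p_j}$, and for $x$ in the $\F$-basis of $Y_S$ or of some $Y_{p_i}$ with $i<j$.
\item[(B)] The signs $(-1)^{b(y_1,y_2)}$, for $j>s_0$ with $g_j=1$, where $y_1,y_2$ is the $\F_2$-basis of $Y_{p_j}$.
\item[(C)] The symbols $\leg n{p_i}=\leg{p_i^*}n$, for $i\le s_0$.
\item[(D)] The symbols $\leg un$, for $u$ in a basis of a complement to $\langle\Delta\rangle$ in $\Q(S,2)$.
\end{enumerate}
Given $\fp_1,\dots,\fp_{s_0}$, the signs (C) determine $b_{m,\epsilon}$, and (A) and (B) parametrize its admissible extensions bijectively. The types determine $\leg\Delta{mn}$, and then (D) decides whether $d_0mn\in\cC$. So the summand on the left is a bounded function of $\fp_1,\dots,\fp_{s_0}$ and of the signs. Its average over all values of the signs is the summand on the right. Expand this function in the $\exp(O((\log\log X)^2))$ products of the signs. It then suffices to prove that
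\begin{equation}\label{eq:goal}
\sum_{\fp_1,\dots,\fp_s}\varphi(\fp_1,\dots,\fp_{s_0})\,\Psi\ll_B X\exp\big(-(\log z)^{1/5}\big).
\end{equation}
Here $\Psi$ is the product of a nonempty set of the signs, $|\varphi|\le1$, and $\varphi$ vanishes when some $d_L$ divides $m$.

By Lemma \ref{lem:form}(iv), the sign (B) with index $j$ is a function of $\fp_j$ times
$$\prod_{i<j}\chi_{p_i}(\fp_j)\prod_{i>j}\chi_{p_j^*}(\fp_i).$$
Together with \eqref{eq:symbol}, this writes $\Psi$ as a product of functions of single primes and of factors $\psi_{ij}(\fp_j)$, for $i<j$ and $j>s_0$, where
$$\psi_{ij}=\chi_u\prod_x\chi_{\beta(x),y_x}.$$
In this formula $x$ runs over the $\F$-basis of $Y_{p_i}$, and $u$ is one of $1$, $p_i$, $p_i^*$, $p_ip_i^*$. The choice among these four and the vectors $y_x\in V^{g_j}$ depend only on $\Psi$, $i$ and $j$. The character $\psi_{ij}$ varies with $\fp_i$, and it is unramified outside $S\cup\{p_i\}$.

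Call $(i,j)$ \emph{linked} if some $y_x$ is nonzero or if $u$ has odd valuation at $p_i$. Then $\psi_{ij}$ is ramified above $p_i$. This follows from Lemma \ref{lem:independent}, applied to the closed subgroup generated by the inertia groups above $p_i$. Recall that $g_{j'}\ne1$ for some $j'>s_0$. There is no sign (B) with index $j'$. So if $\Psi$ contains the sign (B) with index $j$, then $j$ and $j'$ form a linked pair.

Put $z_1=\exp((\log z)^{1/4})$. If there are linked pairs, choose one, $(i,j)$, with $i$ maximal, and consider the terms with $p_i>z_1$. Fix the other $s-2$ marked primes, and let $X'$ be $X$ divided by the product of their norms. Restrict $p_i$ to a dyadic range $(P,2P]$ with $P\ge z_1$. Then $p_j$ runs over a subinterval of $(P,X'/P]$ that depends on $p_i$. The summand is $\psi_{ij}(\fp_j)$ times a bounded function of $\fp_i$ and a bounded function of $\fp_j$. Different $p_i$ give different characters $\psi_{ij}$. By Lemma \ref{lem:analytic}(ii), the sum is $O(X'z_1^{-1/98}\log X)$. There are $O(\log X)$ dyadic ranges, and the sum of $X'$ over the other primes is $O(X(\log X)^6)$. So these terms satisfy \eqref{eq:goal}.

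In the remaining terms, every linked pair $(i,j)$ has $p_i\le z_1$, and hence $i\le s_0$. In particular $\Psi$ contains no sign (B). Therefore $\Psi=\prod_{j>s_0}\psi_j(\fp_j)$, where $\psi_j=\chi_u\prod_x\chi_{\beta(x),y_{x,j}}$ depends only on $\fp_1,\dots,\fp_{s_0}$. Here $x$ runs over the $\F$-basis of $Y_S\oplus Y_m$, and $u$ comes from (C) and (D).

Since $\Psi$ is a nonempty product, either some $y_{x,j}$ is nonzero or $u$ is not a square in $M$. Restriction to $G_M$ is injective on $H^1(\Q,V)$. So Lemma \ref{lem:independent} gives an index $j>s_0$, depending only on $\Psi$, for which $\psi_j$ is nontrivial on $G_M$.

Fix all the marked primes except $\fp_j$. Detect the Artin symbol of $\fp_j$ by the characters $\vartheta$ of $\Gal(M/M^{g_j})$. Each $\psi_j\vartheta$ is nontrivial. Outside $S$, it is ramified only above primes $p_i\le z_1$. So its conductor has norm $O(z_1^{6s})$, which is less than $\exp((\log z)^{1/3})$. It is not exceptional, because no $d_L$ divides $m$. Now apply Lemma \ref{lem:analytic}(i) to the sum over $\fp_j$, noting that there are only $O(\sqrt x)$ primes of degree greater than one and norm at most $x$. Summing over the other primes as before proves \eqref{eq:goal}.
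\end{proof}

\section{Proof}\label{sec:proof}

We first prove the expansions in Theorems \ref{thm:main} and \ref{thm:family}. After enlarging $S$, a congruence family is a finite disjoint union of $S$-classes. So we fix an $S$-class $\cC$. We may assume that $r$ has the parity of $\cC$, since otherwise the count is zero. For square-free $N$ prime to $S$, define
\begin{alignat*}{3}
f_k(N)&=2^{-k\|N\|},&\qquad a_k(m)&=\nu_k(r)\,\Ex_\epsilon\,\phi_k(|\ker b_{m,\epsilon}|)&\qquad&\text{(generic case)},\\
f_k(N)&=\mu_k^{\|N\|/2},& a_k(m)&=R_k\,\nu_{2k}(r)\,\Ex_\epsilon\,4^{-kt(b_{m,\epsilon})}&&\text{(cyclic case)}.
\end{alignat*}
The mean of $f_k$ on the primes is $\frac13+\frac12\,2^{-k}+\frac16\,4^{-k}$ in the generic case, and $\frac23+\frac13\mu_k$ in the cyclic case. Both equal $1-\alpha_k$.

Whenever $1+\sigma\leg\Delta{mn}\ne0$, the parity hypothesis of Lemma \ref{lem:generic} or Lemma \ref{lem:cyclic} holds. Since $|Y_0|\ll4^{\omega(m)}$, we have $a_k(m)\ll4^{k\omega(m)}$ and
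$$\Ex_\epsilon P_r(b_{m,\epsilon},n)=\sum_{k<K}a_k(m)f_k(n)+O\big(4^{K\omega(m)}f_K(n)\big).$$
Insert this in Proposition \ref{prop:equi} and apply Lemma \ref{lem:lsd}. In the generic case the mean of $f_k(p)\leg\Delta p$ lies in $[0,\frac13]$, and $\alpha_K<\frac23$. So the terms containing $\sigma$ go into the error. For $\log z\le\log X\le(\log z)^B$ we obtain
\begin{equation}\label{eq:withz}
\Sigma(X,w)=\sum_{k<K}C_k(z,w)\frac X{(\log X)^{\alpha_k}}+O_B\left(\frac{X(\log z)^C}{(\log X)^{\alpha_K}}\right),
\end{equation}
where $C=4^K+2$ and
\begin{equation}\label{eq:Ck}
C_k(z,w)=2^{-|S|}\,\kappa(f_k,z)\sum_m\frac{w(m)a_k(m)}m.
\end{equation}
The exponent $C$ does not depend on $B$, and this lets us remove the dependence on $z$.

Let $z_0\ge8$ exceed the primes in $S$, and suppose that $w$ depends only on the prime factors up to $z_0$ of its argument. Then $\Sigma(X,w)$ is the same for all $z\ge z_0$. Subtract the formulas \eqref{eq:withz} for $z$ and $z^2$, at the $K$ points given by $\log X=2^i(\log z)^B$ with $1\le i\le K$. These points are in the permitted range if $B$ is replaced by $B+K$. We get
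$$\sum_{k<K}2^{-i\alpha_k}\,\frac{C_k(z^2,w)-C_k(z,w)}{(\log z)^{B\alpha_k}}\ll_B(\log z)^{C-B\alpha_K}\qquad(1\le i\le K).$$
The Vandermonde matrix $(2^{-i\alpha_k})$ is invertible. Hence, for $k<K$,
$$C_k(z^2,w)-C_k(z,w)\ll_B(\log z)^{C-B(\alpha_K-\alpha_k)}.$$
As $B$ is arbitrary, $C_k(z,w)$ has a limit $C_k(w)$ along the sequence $z=z_0^{2^i}$, $i\ge0$. For these $z$ and every $A>0$,
\begin{equation}\label{eq:limit}
C_k(z,w)=C_k(w)+O_{k,A}\big((\log z)^{-A}\big).
\end{equation}
The implied constant is independent of $z_0$ and $w$.

Now use \eqref{eq:withz} with $K+1$ in place of $K$. For large $X$, choose $z$ in the sequence with $\log z\asymp(\log X)^\delta$, where $\delta=(\alpha_{K+1}-\alpha_K)/(4^{K+1}+2)$. Taking $B=2/\delta$ and $A=1/\delta$, we find
$$\Sigma(X,w)=\sum_{k<K}C_k(w)\frac X{(\log X)^{\alpha_k}}+O\left(\frac X{(\log X)^{\alpha_K}}\right).$$
The count for $\cC$ is $\Sigma(X/|d_0|,1)+O(1)$. Rescaling $X$ by a constant changes $(\log X)^{-\alpha_k}$ by $O(1/\log X)$. So the expansions follow, with $c_k(r,\cC)=C_k(1)/|d_0|$.

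Since $a_0(m)=\nu_0(r)$, the leading term says that a proportion $\nu_0(r)$ of the class has Selmer rank $r$. It is known that half of all square-free $D$ give each parity; this follows, for instance, from \cite[Theorem 1.5]{smith1}. Thus ranks $0$ and $1$ contribute $6\nu/\pi^2$ and $12\nu/\pi^2$ to $c_0$.

\medskip
We turn to the signs of the coefficients, beginning with the cyclic case. For $p\notin S$, put $t_p=1$ if $\beta(e_0)$ is nonzero in $H_p$, and $t_p=0$ otherwise. The relations \eqref{eq:admissible} hold equally at the primes dividing $m$, so
$$t(b_{m,\epsilon})=t(b_1)+\sum_{p\mid m}t_p.$$
Because $e_0\ne0$, the class $\beta(e_0)$ maps $G_M$ onto $V$. The primes with $t_p=1$ therefore form a Chebotarev set of density $\frac13\cdot\frac34$. So $4^{-kt_p}$ has mean $\frac34+\frac14\,4^{-k}=1-\alpha_k$. Letting $z\to\infty$ in \eqref{eq:Ck}, we obtain the convergent product
$$C_k(1)=\frac{R_k\,\nu_{2k}(r)\,4^{-kt(b_1)}}{2^{|S|}\,\Gamma(1-\alpha_k)}\prod_{p\in S}\Big(1-\frac1p\Big)^{1-\alpha_k}\prod_{p\notin S}\Big(1+\frac{4^{-kt_p}}p\Big)\Big(1-\frac1p\Big)^{1-\alpha_k}.$$
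By Lemma \ref{lem:invert}, it is positive when $r\in\{0,1\}$ has the parity of $\cC$. This completes both theorems in the cyclic case.

\medskip
Now assume the generic case and fix $k\ge1$. For each class, let $r\in\{0,1\}$ have the parity of that class, so that $\nu_k(r)$ has sign $(-1)^k$. Fix a positive square-free $m_0$ prime to $S$. Let $w(N)$ be $1$ if the product of the primes up to $z_0$ dividing $N$ is $m_0$, and $0$ otherwise. This condition defines a congruence family inside $\cC$. At $z=z_0$ the sum \eqref{eq:Ck} has a single term, so \eqref{eq:limit} gives
\begin{equation}\label{eq:sieved}
C_k(w)=2^{-|S|}\,\kappa(f_k,z_0)\,\frac{a_k(m_0)}{m_0}+O\big((\log z_0)^{-2}\big).
\end{equation}
Here $\kappa(f_k,z_0)\gg1/\log z_0$. If $a_k(m_0)\ne0$, then $C_k(w)$ has the sign of $a_k(m_0)$ for all large $z_0$.

Given a square-free $d$, enlarge $S$ to contain its prime factors. Let $\cC$ be the class of $d$, and take $m_0=1$. Then $d_0=d$, and
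$$a_k(1)=\nu_k(r)\,\phi_k\big(|\Sel(E_d)|\big).$$
For example, $a_1(1)=\frac\nu3\,(3-|\Sel(E_d)|)$, which is never zero. Every Selmer rank occurs among the twists of $E$ \cite[Theorem 1.5]{smith1}. So by Lemma \ref{lem:generic} both signs occur, and Theorem \ref{thm:family} is proved.

It remains to find twists with $c_k(E_d)\neq0$. Choose primes $p_1,\dots,p_s\notin S$ in turn, with $\|p_i\|=1$, such that every class unramified outside $S\cup\{p_1,\dots,p_{i-1}\}$ pairs trivially with $Y_{p_i}$. This is possible by \eqref{eq:symbol}, Lemma \ref{lem:independent} and the Chebotarev theorem. Put $m_0=p_1\cdots p_s$. By Lemma \ref{lem:form}(ii) and (iii), we have $Y_{m_0}\subset\ker b_{m_0,\epsilon}$ for every $S$-class and every $\epsilon$. Since $\phi_k$ is monic, for large $s$ the number $a_k(m_0)$ has sign $(-1)^k$ for every $S$-class.

For a positive square-free $P$ and $e\mid P$, let $\cF_{P,e}$ be the family defined by $\gcd(D,P)=e$. Take $P=\prod_{p\le z_0}p$ with $z_0$ large. Summing \eqref{eq:sieved} over the classes with $d_0=\pm1$ shows that $c_k(\cF_{P,m_0})\ne0$.

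For $d\mid P$, the map $D\mapsto D'=dD/\gcd(d,D)^2$ is an involution of the square-free integers, and $(E_d)_D\cong E_{D'}$. The condition $|D|<X$ becomes $|D'|<X\gcd(d,D')^2/d$. Therefore
\begin{equation}\label{eq:transform}
c_k(E_d)=\sum_{e\mid P}\frac{\gcd(d,e)^2}d\,c_k(\cF_{P,e})\qquad(d\mid P).
\end{equation}
The matrix of this system is the tensor product over $p\mid P$ of the invertible matrices $\left(\begin{smallmatrix}1&1\\1/p&p\end{smallmatrix}\right)$. So $c_k(E_d)\ne0$ for some $d\mid P$.

Finally, let $p\nmid P$ be a prime with $\|p\|=0$. For $m$ prime to $p$, the forms $b_{mp,\epsilon}$ and $b_{m,\epsilon}$ have the same distribution as $\epsilon$ varies, so $a_k(mp)=a_k(m)$. By \eqref{eq:Ck}, $c_k(\cF_{Pp,ep})=c_k(\cF_{Pp,e})/p$ for all $e\mid P$. Formula \eqref{eq:transform}, with $Pp$ in place of $P$, now gives $c_k(E_{dp})=c_k(E_d)$. There are infinitely many such $p$, and Theorem \ref{thm:main} is proved.

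\medskip
We finish with Corollary \ref{cor:main}. As $E(\Q)[2]=0$, we have
$$\dim\Sel(E_D)=\operatorname{rank}E_D(\Q)+\dim\Sha(E_D)[2].$$
So the first count in the corollary is that of the twists of Selmer rank $0$. If $\Sha(E_D)$ is finite, the Cassels--Tate pairing shows that $\dim\Sha(E_D)[2]$ is even. The second count is then that of the twists of Selmer rank $1$. Both expansions follow from Theorem \ref{thm:family}. Their leading coefficients, and the positivity in the cyclic case, were obtained above. \qed

\end{document}
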